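\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sesh}{Sesh}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Birational rigidity and stability]{Birational rigidity and stability of singular Fano varieties and of fibers of Mori fiber spaces}
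\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a birationally rigid Fano $n$-fold with terminal singularities is slope stable if its index is at most $n+1$, and K-stable if its alpha invariant is at least $1/2$. We also prove that the general fiber of a birationally rigid Mori fiber space is K-polystable whenever it is smooth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Mori fiber space is \textit{birationally rigid} if it is essentially the only Mori fiber space in its birational class. A Fano variety is \textit{birationally superrigid} if, in addition, all its birational self-maps are biregular. Both notions go back to the theorem of Iskovskikh and Manin on quartic threefolds \cite{IM71}.

Odaka and Okada \cite{OO13} found a link between these notions and stability. They showed that a birationally superrigid Fano manifold of index $1$ with base point free anticanonical system is slope stable in the sense of Ross and Thomas \cite{RT07}. The aim of this paper is to carry this link over to singular varieties which are merely rigid, and to Mori fiber spaces over an arbitrary base.

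In this introduction a Fano variety is $\Q$-factorial and terminal, of Picard rank $1$. Our first main result is as follows.

\begin{Thm}\label{thm:main}
Let $X$ be a birationally rigid Fano variety of dimension $n\ge2$.
\begin{enumerate}
\item If the Fano index of $X$ is at most $n+1$, then $(X,-K_X)$ is slope stable.
\item If $\alpha(X)\ge\frac12$, then $X$ is K-stable. If $\alpha(X)<\frac12$, then
\[
\delta(X)\ge\frac{n+1}{n-1+\alpha(X)^{-1}}.
\]
\end{enumerate}
\end{Thm}

Part (1) removes smoothness and base point freeness from the theorem of \cite{OO13} and replaces superrigidity by rigidity. Its condition on the index is automatic for manifolds.

The work closest to part (2) is that of Stibitz and Zhuang \cite{SZ19}, who proved that a birationally \textit{superrigid} Fano variety with $\alpha(X)\ge\frac12$ is K-stable. Their proof needs all movable anticanonical boundaries to be log canonical, which is not known to follow from rigidity. Kim, Okada and Won, who conjectured in \cite{KOW18} that rigid Fano varieties are K-stable, left the extension of this criterion to the rigid case open in \cite[\S1.3]{KOW23}. Since then, quasismooth rigid threefolds in weighted projective spaces have been treated family by family, by estimating local delta invariants at the maximal centers \cite{CO24}, \cite{Ok26}.

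\begin{Ex}
A quasismooth Fano threefold weighted hypersurface of index $1$ is birationally rigid \cite{ChP17} and has $\alpha\ge\frac12$ \cite{KOW23}. In $45$ of the $95$ families the general member is not superrigid, so \cite{SZ19} does not apply directly. Theorem \ref{thm:main} gives the K-stability of all these threefolds, first proved by Campo and Okada \cite{CO24}, with no further computation.
\end{Ex}

Our second main result needs no assumption on the alpha invariant. The varieties in its conclusion are not restricted in Picard rank or in index.

\begin{Thm}\label{thm:mfs}
Let $\cX\to\cS$ be a birationally rigid Mori fiber space whose generic fiber is locally factorial. Then its general fiber is K-polystable.
\end{Thm}

In particular, a smooth general fiber of a birationally rigid Mori fiber space carries a K\"ahler--Einstein metric, by \cite{CDS15}, \cite{Ti15}. Rigid conic bundles show that one cannot expect K-stability here.

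Both theorems follow from a more technical one. It allows a non-closed field, a finite group action, and more than one Mori fiber space in the birational class. The terminology is explained in subsection \ref{ss:rigid}.

\begin{Thm}\label{thm:tech}
Let $\Bbbk$ be a field of characteristic $0$ and $G$ a finite group. Let $X$ be a $G$-solid $G$-Fano variety of dimension $n\ge2$ over $\Bbbk$, and assume that $(-K_{X'})^n\le(-K_X)^n$ for every model $X'$ of $X$.
\begin{enumerate}
\item If $\Bbbk=\C$, $G=\{1\}$ and every model has index at most $n+1$, then $(X,-K_X)$ is slope stable.
\item If $0<\alpha_0\le\frac12$ and every model has $\alpha_G\ge\alpha_0$, then $\delta(X_{\bar\Bbbk})\ge(n+1)/(n-1+\alpha_0^{-1})$. If $\alpha_0=\frac12$, then $X_{\bar\Bbbk}$ is K-polystable.
\item If all models are $G$-factorial and have the same index, then $X_{\bar\Bbbk}$ is K-polystable.
\end{enumerate}
When $\Bbbk=\C$ and $G=\{1\}$, K-polystable may be replaced by K-stable.
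\end{Thm}

For instance, every $G$-birationally rigid Fano manifold is K-polystable, and it is K-stable if $G$ is trivial and $n\ge2$. This strengthens the equivariant statement at the end of \cite[Section 4]{OO13}.

The proof rests on three observations.
\begin{itemize}
\item Very singular pluri-anticanonical divisors stay effective on another model, so the degree of that model limits how many there are.
\item This comparison can be repeated with the valuation fixed. The supremum over all models then obeys a much better bound than a single step provides.
\item If the divisors of a model are Cartier, a Wronskian argument can replace the bound on the alpha invariant.
\end{itemize}
The first is a volume version of the untwisting in the Sarkisov program \cite{Co95}. Our use of concavity of volume functions follows \cite{SZ19}, which builds on work of Fujita. The sources of the third are given in subsection \ref{ss:wronski}.

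Section \ref{sec:pre} collects definitions and known results. Parts (1), (2) and (3) of Theorem \ref{thm:tech} are proved in sections \ref{sec:slope}, \ref{sec:alpha} and \ref{sec:fact}, respectively. The last section describes what we have not proved. The ground field is $\C$ unless a field $\Bbbk$ is specified.

\section{Preliminaries}\label{sec:pre}

\subsection{Birational rigidity and solidity}\label{ss:rigid}
Let $\Bbbk$ and $G$ be as in Theorem \ref{thm:tech}. Varieties over $\Bbbk$ are geometrically integral. A normal $G$-variety is \textit{$G$-factorial} (resp.\ \textit{$G\Q$-factorial}) if every $G$-invariant Weil divisor on it is Cartier (resp.\ $\Q$-Cartier).

\begin{Def}
A \textit{$G$-Mori fiber space} is an equivariant contraction $\cX\to\cS$ of normal projective varieties with $\dim\cS<\dim\cX$ such that $\cX$ is terminal and $G\Q$-factorial, $-K_\cX$ is relatively ample, and the invariant relative Picard rank is $1$. If $\cS$ is a point, $\cX$ is a \textit{$G$-Fano variety}.

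A \textit{model} of a $G$-Fano variety $X$ is a $G$-Mori fiber space together with an equivariant birational map from $X$ to it. We call $X$ \textit{$G$-solid} if all its models are $G$-Fano varieties. We call it \textit{$G$-birationally rigid} if moreover they are all equivariantly isomorphic to $X$, up to an automorphism of $G$.
\end{Def}

We drop $G$ when it is trivial. Following \cite{Co00}, a Mori fiber space $\cX\to\cS$ is \textit{birationally rigid} if, for every Mori fiber space $\cX'\to\cS'$ with $\cX'$ birational to $\cX$, there are compatible birational maps $\cX\dashrightarrow\cX'$ and $\cS\dashrightarrow\cS'$ which induce an isomorphism of generic fibers.

On a $G$-Fano variety $X$, the numerical classes of invariant Weil divisors form an infinite cyclic group. Let $H$ be its ample generator. The \textit{index} of $X$ is the integer $r$ with $-K_X\equiv rH$. The invariant $\alpha_G(X)$ is the infimum of the log canonical thresholds of the invariant effective $\Q$-divisors $\Delta\sim_\Q-K_X$ defined over $\Bbbk$.

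\begin{Lem}\label{lem:KO}
Let $X$ be a klt Fano $n$-fold over $\bar\Bbbk$ with $-K_X\equiv rH$, where $H$ is Cartier and $r$ is an integer. Then $r\le n$ or $X\cong\mathbb P^n$.
\end{Lem}

\begin{proof}
If $r>n$, Kawamata--Viehweg vanishing gives $\chi(tH)=\binom{t+n}{n}$. So $(H^n)=1$ and $h^0(H)=n+1$, and these equalities characterize $\mathbb P^n$ by \cite{KO73}.
\end{proof}

We use the following consequences of \cite{BCHM10}, which hold equivariantly and over $\Bbbk$ (see \cite{Pr21}). Terminal models of klt pairs exist, and a divisor of log discrepancy at most $1$ over a klt pair can be extracted. For a klt or dlt pair whose log canonical class is not pseudoeffective over the base, a suitable minimal model program (MMP) ends with a contraction of fiber type. On a variety of Fano type one can run a terminating MMP for any divisor. On such a variety, numerical and $\Q$-linear equivalence agree.

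\subsection{Seshadri constants and slope stability}
Let $X$ be a Fano $n$-fold, $L=-K_X$, and $0\ne I\subsetneq\cO_X$ an ideal. Let $\hat X$ be the blow up along $I$, with $I\cO_{\hat X}=\cO(-E_I)$. We omit pullbacks from the notation. The Seshadri constant $\Sesh(I)$ is the supremum of the $x$ for which $L-xE_I$ is ample. For divisible $k$ write
\[
\chi\bigl(\hat X,k(L-xE_I)\bigr)=a_0(x)k^n+a_1(x)k^{n-1}+\cdots .
\]
The slope of $(X,L)$ is $n/2$, and the slope of $I$ with respect to $c$ is
\[
\mu_c(I)=\frac{\int_0^c\bigl(a_1(x)+\frac12a_0'(x)\bigr)dx}{\int_0^ca_0(x)\,dx}.
\]
Slope stability \cite[Definition 4.17]{RT07} asks that $\mu_c(I)<n/2$ for all $I$ and all $0<c<\Sesh(I)$, and also for $c=\Sesh(I)$ under a saturation condition. This is equivalent to the definition in \cite{OO13}, by \cite[Theorem 4.18]{RT07}. We will prove the inequality for all $0<c\le\Sesh(I)$.

Let $Y$ be the normalization of $\hat X$. For $0<x<\Sesh(I)$, normalizing can only increase $a_1(x)$. Asymptotic Riemann--Roch on $Y$ therefore gives $2(n-1)!\,a_1(x)\le-K_Y\cdot(L-xE_I)^{n-1}$. Since $n!\,a_0(x)=(L-xE_I)^n$, the inequality $\mu_c(I)<n/2$ follows from
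\begin{equation}\label{eq:slope}
\int_0^c\bigl(K_{Y/X}+(1-x)E_I\bigr)\cdot(L-xE_I)^{n-1}\,dx>0 .
\end{equation}

\subsection{K-stability}
Let $X$ be a $G$-Fano $n$-fold over $\Bbbk$ and $L=-K_X$. For a geometrically irreducible divisor $E$ over $X$, let $A_X(E)$ be its log discrepancy and put
\[
S_X(E)=\frac1{(L^n)}\int_0^\infty\vol(L-xE)\,dx,\qquad\beta_X(E)=A_X(E)-S_X(E).
\]
The invariant $\delta(X_{\bar\Bbbk})$ is the infimum of $A/S$ over all prime divisors over $X_{\bar\Bbbk}$. K-semistability is equivalent to $\delta\ge1$.

\begin{Def}
A $G$-invariant geometrically irreducible divisor $E$ over $X$ is \textit{admissible} for $X$ if it is a log canonical place of a log canonical pair $(X,\Delta)$ with $0\le\Delta\sim_\Q L$.
\end{Def}

By averaging, $\Delta$ can be taken $G$-invariant and defined over $\Bbbk$.

\begin{Thm}\label{thm:val}
If $\delta(X_{\bar\Bbbk})<1$, then $\delta(X_{\bar\Bbbk})$ is the infimum of $A_X(E)/S_X(E)$ over admissible $E$. If $\beta_X(E)>0$ for all admissible $E$, then $X_{\bar\Bbbk}$ is K-polystable, and it is K-stable when $\Bbbk=\C$ and $G=\{1\}$.
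\end{Thm}

\begin{proof}
The first statement follows from \cite[Theorem 1.2]{Zh21}, and it gives K-semistability in the second. A nontrivial normal equivariant test configuration with vanishing Donaldson--Futaki invariant is then special \cite[Theorem 7]{LX14}. Its central fiber defines a divisor $E$ over $X$ with $\beta_X(E)=0$ by \cite{Fu19}, and $E$ is admissible by \cite[Appendix A]{BLX22}. So no such test configuration exists. Finally, equivariant K-polystability over $\Bbbk$ implies K-polystability of $X_{\bar\Bbbk}$ by \cite[Theorem 1.1]{Zh21}.
\end{proof}

We recall the following fact on Okounkov bodies \cite{LM09}, \cite[Section 1]{KK12}. Let $\Gamma\subset\N^m\times\N$ be a graded semigroup which generates $\mathbb Z^{m+1}$, with $\Gamma_0=\{0\}$ and $\#\Gamma_k=O(k^m)$. Then the closed convex hull $\mathsf P$ of $\bigcup_{k>0}\Gamma_k/k$ is a compact convex body, and $\#\Gamma_k\sim\vol(\mathsf P)k^m$. Consequently the sets $\Gamma_k/k$ equidistribute in $\mathsf P$.

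\begin{Lem}\label{lem:conc}
The function $\bigl((L^n)-\vol(L-xE)\bigr)^{1/n}$ is concave for $x\ge0$. Hence $\bigl(V-\vol(L-xE)\bigr)/x^n$ is nonincreasing for $x>0$, for any $V\ge(L^n)$.
\end{Lem}

\begin{proof}
Let $\mathsf P$ be the Okounkov body of $L$ for a flag beginning with $E$ on a resolution of $X_{\bar\Bbbk}$. Then $(L^n)-\vol(L-xE)$ is $n!$ times the volume of $\mathsf P\cap\{y_1\le x\}$. These sets are nonempty for $x\ge0$, since $L$ is ample on $X$. Apply the Brunn--Minkowski inequality.
\end{proof}

\section{Stability along subschemes}\label{sec:slope}

In this section we prove Theorem \ref{thm:tech} (1) by checking \eqref{eq:slope}. Put $V=(L^n)$, $\epsilon=\Sesh(I)$ and $g(x)=(L-xE_I)^n$. The function $g$ is strictly decreasing on $[0,\epsilon]$. Fix a log resolution $\tilde X\to Y\to X$ of $I$, and let
\[
x_0=\min_F\frac{A_X(F)-1}{\ord_F(I)},
\]
where $F$ runs over the prime divisors on $\tilde X$ with $\ord_F(I)>0$. Then $K_{Y/X}\ge x_0E_I$. As $X$ is terminal, $x_0=0$ exactly when $I$ vanishes along a divisor of $X$.

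\begin{Lem}\label{lem:decay}
For $x_0\le x<\epsilon$ we have $x-x_0<n+1$ and
\[
g(x)\le V\Bigl(1-\frac{x-x_0}{n+1}\Bigr)^n .
\]
\end{Lem}

\begin{proof}
It suffices to find a model $X'$ and a nonzero effective integral divisor $E'$ on it with
\begin{equation}\label{eq:push}
g(x)\le\vol\bigl(-K_{X'}-(x-x_0)E'\bigr).
\end{equation}
Indeed $E'\equiv-dK_{X'}$ with $d\ge1/(n+1)$, and $(-K_{X'})^n\le V$. If $x_0=0$, take $X'=X$ and let $E'$ be a prime divisor along which $I$ vanishes.

Suppose $0<x_0<\epsilon$, so that $E_I$ is exceptional over $X$. Choose a rational $x_1\in(x_0,\epsilon)$, a large divisible $k$, and a general $M\in|k(L-x_1E_I)|$ on $\tilde X$. Put $\tilde\Delta=\frac{x_0}{kx_1}M$, and let $\Delta$ be its image on $X$. The pair $(\tilde X,\tilde\Delta)$ is terminal, and
\[
K_{\tilde X}+\tilde\Delta=(K_X+\Delta)+(K_{\tilde X/X}-x_0E_I).
\]
The last summand is effective and exceptional. Its support omits at least one exceptional component $F_0$ of $E_I$. The $(K_{\tilde X}+\tilde\Delta)$-MMP over $X$ contracts exactly this support. On its output $X_1$ we thus have $-K_{X_1}=L-x_0E_1$, where $E_1$ is the pushforward of $E_I$.

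Since $K_X+\Delta\equiv-(1-x_0/x_1)L$, we can continue with an absolute MMP, which ends with a pair $(X',\Delta')$ having a contraction of fiber type. The prime divisor $M$ moves, so it is never contracted and all the pairs remain terminal. Hence $X'$ is a model, and it is a Fano variety by solidity. Let $E'$ be the pushforward of $E_1$. Pushing sections forward gives \eqref{eq:push}.

It remains to show $E'\ne0$. Every divisor of $X_1$ exceptional over $X$ is a component of $E_1$, because $X$ is terminal. If $E'=0$, then $X\dashrightarrow X'$ extracts no divisor. Both varieties are $\Q$-factorial Fano varieties of Picard rank $1$, so this map is an isomorphism. But $F_0$ has discrepancy $0$ for $(X,\Delta)$, and it has positive discrepancy for $(X',\Delta')$ because the MMP contracted it. This is a contradiction.
\end{proof}

Let $0<c\le\epsilon$. As $K_{Y/X}\ge x_0E_I$, the integral in \eqref{eq:slope} is at least $J/n$, where
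\[
J=\int_0^c(1+x_0-x)(-g'(x))\,dx=(1+x_0)V+(c-1-x_0)g(c)-\int_0^cg(x)\,dx .
\]
If $c\le1+x_0$, the first expression shows $J>0$. Otherwise Lemma \ref{lem:decay} gives $\int_0^cg\le x_0V+V$, so $J\ge0$. The inequality is strict if $x_0>0$, since $g<V$ on $(0,x_0]$.

So \eqref{eq:slope} can fail only if $x_0=0$, $g(x)=V(1-\frac x{n+1})^n$ and $K_{Y/X}=0$. As $X$ is terminal and $\Q$-factorial, this forces $Y=X$. Then $E_I$ is a Cartier divisor on $X$ with $L\equiv(n+1)E_I$, and $X\cong\mathbb P^n$ by Lemma \ref{lem:KO}. Since $\mathbb P^n$ is not solid, Theorem \ref{thm:tech} (1) is proved. \qed

\section{Stability along divisors over the variety}\label{sec:alpha}

In this section we prove Theorem \ref{thm:tech} (2). Everything is $G$-equivariant and defined over $\Bbbk$.

\subsection{Passing to another model}\label{ss:game}
Let $X$ be any $G$-solid $G$-Fano $n$-fold and $E$ an admissible divisor. Write $L=-K_X$ and $A=A_X(E)\ge1$.

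Suppose first that $E$ is exceptional. Let $\Delta$ be as in the definition of admissibility. Using the klt pair $(X,(1-\varepsilon)\Delta)$ we extract $E$ by a morphism $Y\to X$ with exceptional locus $E$. The variety $Y$ is $G\Q$-factorial, of Fano type, and of invariant Picard rank $2$. Run the $(-E)$-MMP on $Y$. After a sequence of flips $Y\dashrightarrow Y'$ we reach a contraction $g\colon Y'\to W$ which is not small, and $E$ is $g$-ample. Flipped curves meet $E$ negatively, so they lie in $E$. Therefore
\begin{equation}\label{eq:open}
Y'\setminus E\ \text{ is an open subset of }X .
\end{equation}

If $g$ were of fiber type, its general fibers would be rationally connected. An MMP over $W$ on a resolution of $Y'$ would then give a model with positive dimensional base, contrary to solidity. So $g$ contracts a reduced divisor $D$, whose geometric components are conjugate under $G$ and the Galois group and are different from $E$. We use the same letters for the transforms of $L$, $D$ and $E$, but we write $E_W=g_*E$.

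On $X$ we have $D\equiv dL$ with $d>0$. Define $T$, $\sigma>0$ and $\eta$ by
\[
T=\frac{\ord_E(D)}d,\qquad g^*E_W=E+\frac1\sigma D,\qquad\eta=T-\frac\sigma d .
\]
On $Y'$ we have $D\equiv d(L-TE)$, and hence
\begin{equation}\label{eq:zar}
L-xE\equiv(T-x)\,g^*E_W+\frac{x-\eta}\sigma D,\qquad K_{Y'}\equiv-L+(A-1)E .
\end{equation}
In particular, every curve $C$ contracted by $g$ satisfies
\begin{equation}\label{eq:ray}
E\cdot C>0,\qquad L\cdot C=\eta\,(E\cdot C),\qquad D\cdot C=-\sigma\,(E\cdot C).
\end{equation}

If $E$ is a divisor on $X$, we put $W=X$ and $E_W=E$, and define $T$ by $L\equiv TE$.

In both cases set $\tau=T-A$. Then $W$ is klt, $E_W$ is ample and $-K_W\equiv(\tau+1)E_W$. We have $\tau\ge0$, since $L-AE$ is $\Q$-effective. By the definition of $T$,
\begin{equation}\label{eq:alphaT}
\alpha_G(X)\,T\le A .
\end{equation}
Pushing forward to $W$, we see that $\vol(L-xE)=0$ for $x\ge T$ and
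\begin{equation}\label{eq:upper}
\vol\bigl(L-(A+t)E\bigr)\le(\tau-t)^n(E_W^n)\qquad(-A\le t\le\tau).
\end{equation}
If $E$ is exceptional and $A+t\ge\eta$, then equality holds by \eqref{eq:zar}.

Let $W^t\to W$ be a $G\Q$-factorial terminal model. It extracts only divisors of discrepancy at most $0$. An MMP on $W^t$ ends with a model $X^+$ of $X$, which we call a \textit{successor} of $X$. Put $A^+=A_{X^+}(E)$.

\begin{Lem}\label{lem:succ}
The divisor $E$ is admissible for $X^+$, and
\begin{equation}\label{eq:lower}
\vol\bigl(-K_{X^+}-(A^++t)E\bigr)\ge(\tau-t)^n(E_W^n)\qquad(-1\le t\le\tau).
\end{equation}
\end{Lem}

\begin{proof}
The crepant transform of $\Delta$ is effective on $Y$, hence on $W$, on $W^t$ and on $X^+$. This proves admissibility.

View sections of $-jK$ on all these varieties as rational sections $u$ of the $j$-th power of the top exterior power of the tangent sheaf. For divisible $j$,
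\begin{equation}\label{eq:incl}
H^0(W,-jK_W)\subset H^0(W^t,-jK_{W^t})\subset H^0(X^+,-jK_{X^+}).
\end{equation}
Let $o(u)$ be the order of $u$ along $E$, computed on any normal variety on which $E$ is a divisor. Then $o(u)=\ord_E(\dv_{X^+}u)-j(A^+-1)$. So the two sides of \eqref{eq:lower} are the volumes of the series of sections with $o(u)\ge j(1+t)$, on $X^+$ and on $W$ respectively.
\end{proof}

\subsection{The supremum over all models}
Now let $X$ be as in Theorem \ref{thm:tech}, put $V=(-K_X)^n$, and fix an admissible $E$. Let $\mathfrak M$ be the set of models for which $E$ is admissible. For $X_i\in\mathfrak M$ we mark the objects of subsection \ref{ss:game} with the index $i$, and we put
\[
v_i(x)=\frac{\vol(-K_{X_i}-xE)}V,\qquad q_i=\frac{\tau_i^n(E_{W_i}^n)}V .
\]
For $X$ itself we write $v$ and $q$. If $X_2$ is a successor of $X_1$, then \eqref{eq:upper} and \eqref{eq:lower} give
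\begin{equation}\label{eq:chain}
v_1(A_1)\le q_1\le v_2(A_2)\le1 .
\end{equation}

\begin{Prop}\label{prop:sup}
Let $\lambda\ge1$. Assume that each $X_i\in\mathfrak M$ satisfies $\tau_i\le\lambda A_i$ or $q_i\le\lambda/(1+\lambda)$. Then $q_i\le\lambda/(1+\lambda)$ for all $X_i\in\mathfrak M$, and
\begin{equation}\label{eq:beta}
(n+1)\beta_X(E)\ge(1-q)A-q\tau\ge\frac{A-\lambda\tau}{1+\lambda}.
\end{equation}
\end{Prop}

\begin{proof}
Let $q^*\le1$ be the supremum of the $q_i$, and suppose $q^*>\lambda/(1+\lambda)$. Take $X_1\in\mathfrak M$ with $q_1>\lambda/(1+\lambda)$, and a successor $X_2$. By \eqref{eq:chain} we have $q_2\ge v_2(A_2)\ge q_1$, so $\tau_2\le\lambda A_2$. For $0<s<1$, inequality \eqref{eq:upper} and Lemma \ref{lem:conc} give
\begin{align*}
1-q^*(1-s)^n&\le1-v_2(A_2+s\tau_2)\\
&\le\Bigl(1+\frac{s\tau_2}{A_2}\Bigr)^n\bigl(1-v_2(A_2)\bigr)\le(1+\lambda s)^n(1-q_1).
\end{align*}
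Letting $q_1$ tend to $q^*$, we get $1-q^*(1-s)^n\le(1+\lambda s)^n(1-q^*)$. The two sides agree at $s=0$. Comparing derivatives there gives $q^*\le\lambda(1-q^*)$, a contradiction.

On $[0,A]$, Lemma \ref{lem:conc} and \eqref{eq:chain} give $1-v(x)\ge(1-q)(x/A)^n$. Together with \eqref{eq:upper} this yields
\[
\beta_X(E)=\int_0^A(1-v(x))\,dx-\int_A^Tv(x)\,dx\ge\frac{(1-q)A-q\tau}{n+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tech} (2)]
Put $\lambda=\alpha_0^{-1}-1$. By \eqref{eq:alphaT} we have $\tau_i\le\lambda A_i$ on every $X_i\in\mathfrak M$. So \eqref{eq:beta} gives $(n+1)\beta_X(E)\ge(1-\lambda)A$, that is, $S_X(E)\le\frac{n+\lambda}{n+1}A$. The bound on $\delta$ follows from Theorem \ref{thm:val}.

Let $\lambda=1$. It remains to exclude $\beta_X(E)=0$. In that case \eqref{eq:beta} forces $\tau=A$ and $q=\frac12$. Let $X_2$ be a successor of $X$. By \eqref{eq:lower} we have $\tau_2\ge\tau$, and hence $A_2\ge\tau$. Also $v_2(A_2)\le q_2\le\frac12$. For small $s>0$, inequality \eqref{eq:lower} with $t=-s\tau$ and Lemma \ref{lem:conc} give
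\[
1-\tfrac12(1+s)^n\ge1-v_2(A_2-s\tau)\ge\Bigl(1-\frac{s\tau}{A_2}\Bigr)^n\bigl(1-v_2(A_2)\bigr)\ge\tfrac12(1-s)^n .
\]
This is impossible, because $(1+s)^n+(1-s)^n>2$ for $n\ge2$.
\end{proof}

\section{The factorial case}\label{sec:fact}

In this section we check the hypothesis of Proposition \ref{prop:sup}, with $\lambda=1$, under the assumptions of Theorem \ref{thm:tech} (3). The cases $\eta\le A-1$ and $\eta>A-1$ are treated separately. The first needs some preparation.

\subsection{A Wronskian inequality}\label{ss:wronski}
The argument below is an instance of the slope method of Faltings--W\"ustholz \cite{FW94} and Bost \cite{Bo01}. Jets and semistability of the tangent bundle are combined in a related way by Lyu and Zhang \cite{LZ26}. We begin with a lemma on convex bodies.

\begin{Lem}\label{lem:convex}
Let $\mathsf P\subset\R^m_{\ge0}$ be a convex body with barycenter $\theta$, and let $1\le c\le m$. If the projection $P$ of $\mathsf P$ to the first $c$ coordinates has volume at least $1/c!$, then $\theta_1+\dots+\theta_c\ge c/(m+1)$.
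\end{Lem}

\begin{proof}
Write $|y|=y_1+\dots+y_c$. Among the subsets of $\R^c_{\ge0}$ of volume $R^c/c!$, the mean of $|y|$ is smallest on the simplex $\{|y|\le R\}$, where it equals $cR/(c+1)$. This settles the case $c=m$.

Let $l=m-c>0$. The volume of the fiber of $\mathsf P$ over $y\in P$ is a constant multiple of $\rho(y)^l$, where $\rho$ is concave with maximum $1$. Define $R(t)$ by $\vol\{\rho\ge t\}=R(t)^c/c!$. Slicing by these level sets gives
\[
\theta_1+\dots+\theta_c\ge\frac c{c+1}\cdot\frac{\int_0^1t^{l-1}R^{c+1}dt}{\int_0^1t^{l-1}R^c\,dt}.
\]
The function $R$ is concave by the Brunn--Minkowski inequality, so $1\le R(0)\le R(t)-tR'(t)$ almost everywhere. Multiplying by $t^{l-1}R^c$ and integrating by parts, we obtain
\[
\int_0^1t^{l-1}R^c\,dt\le\Bigl(1+\frac l{c+1}\Bigr)\int_0^1t^{l-1}R^{c+1}dt .
\]
Since $1+\frac l{c+1}=\frac{m+1}{c+1}$, the lemma follows.
\end{proof}

For a movable curve class $\gamma$ on a smooth projective variety, the degree of a coherent sheaf is $c_1\cdot\gamma$. We need two results on the resulting slopes.
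\begin{itemize}
\item Harder--Narasimhan filtrations exist, and a tensor product of semistable sheaves is semistable modulo torsion \cite{GKP16}.
\item A foliation all of whose nonzero torsion free quotients have positive degree has algebraic leaves \cite[Theorem 1.1]{CaP19}.
\end{itemize}

Let $H$ be an ample Cartier divisor on a projective variety $X$. Let $Z$ be a smooth projective variety of dimension $m\ge1$, with a morphism $Z\to X$ which is birational onto its image. Let $B$ be a reduced simple normal crossing divisor on $Z$. Denote by $R^Z_k$ the image of $H^0(X,kH)$ in $H^0(Z,kH)$, and by $N_k$ its dimension. For $0\ne s\in R^Z_k$, let $\dv^\circ(s)$ be the divisor of $s$ with the components of $B$ removed.

\begin{Prop}\label{prop:wronski}
Let $\gamma$ be a movable class on $Z$ such that no subsheaf of $\Omega^1_Z(\log B)$ has positive degree. Then, for any choice of bases $s_1,\dots,s_{N_k}$ of the spaces $R^Z_k$,
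\[
\liminf_{k\to\infty}\frac1{kN_k}\sum_{l=1}^{N_k}\dv^\circ(s_l)\cdot\gamma\ \ge\ \frac{-(K_Z+B)\cdot\gamma}{m+1}.
\]
\end{Prop}

\begin{proof}
\textit{Step 1: foliations.} Let $0=\cF_0\subset\dots\subset\cF_b=T_Z(-\log B)$ be the Harder--Narasimhan filtration. Let $c_i$ be the rank of $\cF_i$ and $w_i$ the slope of $\cF_i/\cF_{i-1}$. By assumption $w_1>\dots>w_b\ge0$. For $i<b$, the Lie bracket induces a linear map $\wedge^2\cF_i\to\cF_b/\cF_i$, which vanishes because $2w_i>w_{i+1}$. So each $\cF_i$ is closed under brackets. For $i<b$ its saturation in $T_Z$ has minimal slope at least $w_i>0$, and hence has algebraic leaves.

Using rational first integrals, choose a transcendence basis $y_1,\dots,y_m$ of $\C(Z)$ such that each $\cF_i$ is generically spanned by $\partial_1,\dots,\partial_{c_i}$, where $\partial_l=\partial/\partial y_l$.

\textit{Step 2: a degree estimate.} Order $\N^b$ by declaring $j<j'$ if $j$ is smaller at the last coordinate where they differ. This is a well-order compatible with addition. Let $e_1,\dots,e_b$ be the unit vectors.

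Fix $k$. Dual to evaluation there is an inclusion
\[
\cO_Z(-kH)\subset(R^Z_k)^*\otimes\cO_Z=\cO_Z^{N_k},
\]
with components $s_1,\dots,s_{N_k}$. Vector fields act on $\cO_Z^{N_k}$ componentwise. For $j\in\N^b$, let $\cP_j\subset\cO_Z^{N_k}$ be the coherent subsheaf generated by the local sections $\xi_1\cdots\xi_t(u)$, where $t\ge0$, $u\in\cO_Z(-kH)$, $\xi_l\in\cF_{i_l}$ and $e_{i_1}+\dots+e_{i_t}\le j$. Define $\cP_{<j}$ similarly. Let $r_j$ be the rank of $\cP_j/\cP_{<j}$, and put $\cP=\bigcup_j\cP_j$. By noetherianity only finitely many of these quotients are nonzero.

Interchanging two vector fields, or moving a function past a vector field, changes $\xi_1\cdots\xi_t(u)$ by terms of smaller index. For the interchange we use $[\cF_i,\cF_{i'}]\subset\cF_{\max(i,i')}$. Hence $\cP_j/\cP_{<j}$ is a quotient of
\[
\cO_Z(-kH)\otimes\bigotimes_i(\cF_i/\cF_{i-1})^{\otimes j_i}.
\]
By semistability, and because torsion sheaves have nonnegative degree, its degree is at least $r_j(j\cdot w-kH\cdot\gamma)$.

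On the other hand, put $B_l=\dv(s_l)-\dv^\circ(s_l)$. Logarithmic vector fields preserve the ideals $\cO_Z(-B_l)$, so $\cP\subset\bigoplus_l\cO_Z(-B_l)$. The sheaf $\cP$ has rank $N_k$, because a section is determined by its Taylor series at a general point. Thus $\deg\cP\le-\sum_lB_l\cdot\gamma$, and we conclude that
\begin{equation}\label{eq:wr}
\sum_l\dv^\circ(s_l)\cdot\gamma\ge\sum_jr_j\,(j\cdot w).
\end{equation}

\textit{Step 3: the limit.} Take a very general point $z\in Z$, and translate the $y_l$ so that they are local coordinates at $z$. The \textit{type} of an exponent $a\in\N^m$ is the vector in $\N^b$ with entries $\sum_{c_{i-1}<l\le c_i}a_l$. Order exponents by type, breaking ties lexicographically. Let $\nu(s)$ be the smallest exponent in the Taylor series of $s$ at $z$. This defines a valuation on $\C(Z)$ with value group $\mathbb Z^m$.

At $z$, all the sheaves $\cP_j$ and $\cP_{<j}$, for all $k$, are subbundles. The fiber of $\cP_j$ is spanned by the functionals $s\mapsto\partial^as(z)$ with $a$ of type at most $j$. Therefore $r_j$ is the number of elements of type $j$ in $\Gamma_k=\nu(R^Z_k\setminus0)$.

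We have $\#\Gamma_k=N_k=O(k^m)$. The semigroup $\Gamma$ generates $\mathbb Z^{m+1}$, since $R^Z_k$ is base point free and birational for all large $k$. Let $\mathsf P$ be its Okounkov body and $\theta$ the barycenter of $\mathsf P$. Put $w_{b+1}=0$. By equidistribution and summation by parts,
\begin{equation}\label{eq:lim}
\lim_{k\to\infty}\frac1{kN_k}\sum_jr_j\,(j\cdot w)=\sum_{i=1}^b(w_i-w_{i+1})(\theta_1+\dots+\theta_{c_i}).
\end{equation}

Let $Z_i\subset X$ be the image of the closure of the leaf of $\cF_i$ through $z$. It has dimension $c_i$. A section $s$ is nonzero on $Z_i$ exactly when $\nu(s)\in\N^{c_i}\times0$. So for large $k$ the set $\Gamma_k\cap(\N^{c_i}\times0)$ has $h^0(Z_i,kH)$ elements. Since $H$ is Cartier, $(H^{c_i}\cdot Z_i)\ge1$. Hence $\mathsf P\cap(\R^{c_i}\times0)$ has $c_i$-dimensional volume at least $1/c_i!$. By Lemma \ref{lem:convex}, the right side of \eqref{eq:lim} is at least
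\[
\sum_i\frac{(w_i-w_{i+1})c_i}{m+1}=\frac{-(K_Z+B)\cdot\gamma}{m+1}.
\]
Together with \eqref{eq:wr} this proves the proposition.
\end{proof}

\subsection{Exceptional divisors with $\eta\le A-1$}
We return to the notation of subsection \ref{ss:game}, with $E$ exceptional. Assume that $X$ is $G$-factorial of index $r$. Then $H$ is Cartier, $L\equiv rH$, and $D\equiv eH$ for the positive integer $e=rd$.

\begin{Prop}\label{prop:small}
We have $\beta_X(E)\ge\bigl(1-\frac r{n+1}\bigr)(A-\eta)$.
\end{Prop}

\begin{proof}
We pass to $\bar\Bbbk$, which by the Lefschetz principle we may take to be $\C$. The Picard group of $X$ is torsion free, so $D\sim eH$. Put $\kappa=\eta-A+\sigma$. By \eqref{eq:zar} and \eqref{eq:ray}, every curve $C$ contracted by $g$ satisfies
\[
(K_{Y'}+D+E)\cdot C=-\kappa\,(E\cdot C).
\]
Let $D_1$ be an irreducible component of $D$. Let $Z$ be a common resolution of $D_1\subset X$ and of $D_1\subset Y'$, chosen so that the reduced preimage $B$ of $E\subset Y'$ has simple normal crossings. Let $E_Z$ be the pullback of $E$ from $Y'$ to $Z$.

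\textit{Step 1: adjunction.} Let $D_1^\nu$ be the normalization of $D_1\subset Y'$, and write $(K_{Y'}+D+E)|_{D_1^\nu}=K_{D_1^\nu}+\Diff$ with $\Diff\ge0$. We claim that each prime divisor lying over $E$ has coefficient at least $1$ in $\Diff$.

Cutting by general hyperplanes reduces the claim to a klt surface germ. Such a germ is the quotient of a smooth germ by a finite group acting freely off the origin. On the smooth germ, the coefficient of the different on a branch of the preimage of $D_1$ is at least its intersection number with the preimage of $E$, so it is at least $1$. By the ramification formula the same bound holds on the quotient.

A general complete intersection curve $C$ in a general fiber of $D_1^\nu\to g(D_1)$ avoids the locus over which $Z\to D_1^\nu$ is not an isomorphism. So these curves lift to a covering family on $Z$, contracted over $W$, with
\begin{equation}\label{eq:cover}
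(K_Z+B)\cdot C\le-\kappa\,(E_Z\cdot C),\qquad E_Z\cdot C>0 .
\end{equation}

\textit{Step 2: a curve class.} Suppose $\kappa>0$, and fix a rational $\kappa'\in(0,\kappa)$. The divisor $E_Z$ is semiample over $W$. Choose $0\le\Theta\sim_{\Q,W}\kappa'E_Z$ such that $(Z,B+\Theta)$ is dlt. By \eqref{eq:cover}, $K_Z+B+\Theta$ is not pseudoeffective over $g(D_1)$. An MMP over $g(D_1)$ ends with a $\Q$-factorial dlt pair $(Z',B'+\Theta')$ and an extremal contraction of fiber type. Let $\Phi$ be its general fiber and $B_\Phi=B'|_\Phi$. Then $(\Phi,B_\Phi)$ is log canonical and $-(K_\Phi+B_\Phi)$ is ample.

The map $Z'\dashrightarrow Z$ is an open immersion outside a subset of codimension at least $2$. General complete intersection curves in the fibers $\Phi$ avoid this subset, so they define a movable class $\gamma$ on $Z$. They are contracted over $W$ but not over $Y'$, so we may scale $\gamma$ to have $E_Z\cdot\gamma=1$. Then $-(K_Z+B)\cdot\gamma>\kappa'$.

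We check that $\gamma$ satisfies the hypothesis of Proposition \ref{prop:wronski}, by an argument of Kebekus and Kov\'acs \cite{KeK10}. Suppose that a subsheaf of $\Omega^1_Z(\log B)$ of rank $p$ has positive degree. Its determinant gives a Weil divisor $N$ on $Z'$. The relative Picard rank is $1$, so $N|_\Phi$ is ample. Outside codimension $2$, the sheaf $\Omega^p_{Z'}(\log B')|_\Phi$ is filtered by direct sums of sheaves $\Omega^i_\Phi(\log B_\Phi)$. So for some $i$ there is a nonzero map of reflexive sheaves
\[
\cO_\Phi(N)\to\Omega^{[i]}_\Phi(\log B_\Phi).
\]
By Bogomolov--Sommese vanishing for log canonical pairs \cite[Theorem 7.2]{GKKP11}, a $\Q$-Cartier subsheaf of rank one of the target has Iitaka dimension at most $i$. Hence $i=\dim\Phi$, and $K_\Phi+B_\Phi$ is big. This is a contradiction.

\textit{Step 3: weights on $D_1$.} Filter $R_k=H^0(X,kH)$ by $\ord_E$, and give its subspaces and quotients the induced filtrations. For a filtered space $U$ put $\mathrm w(U)=\sum_{i\ge1}\dim U_{\ge i}$. We claim that
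\begin{equation}\label{eq:wD}
\mathrm w(R^Z_k)\le\Bigl(\frac\eta r-\frac\kappa n+o(1)\Bigr)k\dim R^Z_k .
\end{equation}
Let $s\in R_k$ be nonzero on $D_1$. The strict transform of $\dv(s)$ on $Y'$ is $\Q$-linearly equivalent to $\frac krL-\ord_E(s)E$. Its pullback to $Z$ is effective, and by \eqref{eq:open} it agrees with $\dv(s|_Z)$ outside $B$. So, by \eqref{eq:ray},
\[
0\le\dv^\circ(s|_Z)\cdot\gamma\le\frac{k\eta}r-\ord_E(s)
\]
whenever $\gamma$ is the class of a covering family of curves contracted over $W$, scaled so that $E_Z\cdot\gamma=1$.

If $\kappa\le0$, this already gives \eqref{eq:wD}. If $\kappa>0$, choose sections $s_l\in R_k$ which restrict to a basis of $R^Z_k$ and satisfy $\sum_l\ord_E(s_l)=\mathrm w(R^Z_k)$. Apply Proposition \ref{prop:wronski}, with $m=n-1$, to the class of Step 2. Letting $\kappa'$ tend to $\kappa$ gives \eqref{eq:wD}.

\textit{Step 4: summation.} Let $s_D\in R_e$ be an equation of $D$, so that $\ord_E(s_D)=eT/r$. The space $R_k/s_DR_{k-e}$ injects, compatibly with the filtrations, into the direct sum of the spaces $R^Z_k$ for the components of $D$. This sum has dimension $e(H^n)k^{n-1}/(n-1)!+o(k^{n-1})$. Also
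\[
\mathrm w(s_DR_{k-e})=\mathrm w(R_{k-e})+\frac{eT}r\dim R_{k-e}.
\]
So \eqref{eq:wD} gives
\[
\mathrm w(R_k)-\mathrm w(R_{k-e})\le\frac{e(H^n)}{r\,n!}\,(T+n\eta-r\kappa)\,k^n+o(k^n).
\]
Sum over $k,k-e,k-2e,\dots$ and use $S_X(E)=\lim_kr\,\mathrm w(R_k)/(k\dim R_k)$. We obtain $(n+1)S_X(E)\le T+n\eta-r\kappa$. Finally $r\kappa=r(\eta-A)+e(T-\eta)$ with $e\ge1$ and $T>\eta$. Hence
\[
(n+1)S_X(E)\le(n+1)\eta+r(A-\eta).\qedhere
\]
\end{proof}

\begin{Lem}\label{lem:half}
If $r\le n$ and $\eta\le A-1$, then $\beta_X(E)>0$ and $\tau^n(E_W^n)<\frac12(L^n)$.
\end{Lem}

\begin{proof}
The first claim follows from Proposition \ref{prop:small}. For the second we may assume $\tau>0$. Put $p=\tau^n(E_W^n)/(L^n)$ and $f(x)=1-\vol(L-xE)/(L^n)$. Since $\eta<A$, equality holds in \eqref{eq:upper} for $t\ge0$, so $f(A+t)=1-p(1-t/\tau)^n$ for $0\le t\le\tau$.

By Lemma \ref{lem:conc}, $f^{1/n}$ is concave. Hence $p<1$, and $f^{1/n}$ lies below its right tangent line at $A$. That is, for $0\le t\le A$,
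\[
f(A-t)^{1/n}\le(1-p)^{1/n}\Bigl(1-\frac t{t_0}\Bigr),\qquad t_0=\frac{(1-p)\tau}p .
\]
Integrating, we get
\[
0<(n+1)\beta_X(E)\le(1-p)t_0-p\tau=\frac{(1-2p)\tau}p .\qedhere
\]
\end{proof}

\subsection{Exceptional divisors with $\eta>A-1$}

\begin{Lem}\label{lem:large}
Assume that $X$ is $G$-factorial and that a successor $X^+$ has the same index as $X$. If $E$ is exceptional and $\eta>A-1$, then $T\le2(A-1)$. In particular $\tau<A$.
\end{Lem}

\begin{proof}
Put $a=A-1$, so that $0<a<\eta<T$. By \eqref{eq:zar}, the discrepancy of $D$ over $W$ is $(\eta-a)/\sigma>0$. So $D$ appears neither on $W^t$ nor on $X^+$.

For a $\Q$-Cartier divisor $N$ on $X$, let $N^+$ be the divisor obtained by pulling $N$ back to a common resolution and pushing it forward to $X^+$. Then $L^+\equiv-K_{X^+}+\Xi$, where $\Xi=\sum_F(A_X(F)-1)F$ and $F$ runs over the prime divisors of $X^+$ which are exceptional over $X$. The divisor $D^+$ is big and is supported on these $F$. Hence $\Xi\ne0$.

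As $H$ is Cartier, $H^+$ is an integral invariant divisor. The two indices agree, so $L^+\equiv-\mu K_{X^+}$ for an integer $\mu$. Thus $\Xi\equiv-(\mu-1)K_{X^+}$ and $\mu\ge2$.

Choose $0\le\Delta_0\sim_\Q L$ whose support contains the center of no $F$, and put
\[
\Delta_1=\frac a{dT}D+\Bigl(1-\frac aT\Bigr)\Delta_0 .
\]
Then $\ord_E(\Delta_1)\ge a$. So the pluri-anticanonical section defining a multiple of $\Delta_1$ is regular on $Y$, hence on $W$, and hence on $X^+$ by \eqref{eq:incl}. This means $\ord_F(\Delta_1)\ge A_X(F)-1$ for all $F$, that is, $\frac a{dT}D^+\ge\Xi$. Comparing degrees gives $a\mu/T\ge\mu-1$. So $T\le a\mu/(\mu-1)\le2a$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:tech} (3)]
Projective space is K-polystable, and it is not solid when $\Bbbk=\C$ and $G=\{1\}$. By Lemma \ref{lem:KO} we may therefore assume that the common index $r$ is at most $n$. Fix an admissible $E$. Each $X_i\in\mathfrak M$ has degree at most $V$ and falls into one of three cases.
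\begin{itemize}
\item $E$ is a divisor on $X_i$. Then $A_i=1\le T_i\le n$, so $q_i\le(1-1/n)^n<\frac12$ and $\beta_{X_i}(E)=1-T_i/(n+1)>0$.
\item $E$ is exceptional and $\eta_i\le A_i-1$. Then $q_i<\frac12$ and $\beta_{X_i}(E)>0$, by Lemma \ref{lem:half}.
\item $E$ is exceptional and $\eta_i>A_i-1$. Then $\tau_i<A_i$, by Lemma \ref{lem:large}.
\end{itemize}
So Proposition \ref{prop:sup} applies with $\lambda=1$. It gives $\beta_X(E)>0$ also when $X$ is in the third case. We conclude by Theorem \ref{thm:val}.
\end{proof}

Theorem \ref{thm:main} is the case of Theorem \ref{thm:tech} (1) and (2) in which all models are isomorphic to $X$.

\begin{proof}[Proof of Theorem \ref{thm:mfs}]
We may assume that the relative dimension is at least $2$. Let $\Bbbk=\C(\cS)$ and $G=\{1\}$. The generic fiber $X$ is a $G$-Fano variety over $\Bbbk$. Let $X'\to S'$ be a model of $X$ over $\Bbbk$, and let $X''$ be its generic fiber.

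Choose a morphism $\cX_0\to\cS_0$ of normal complex projective varieties with $\C(\cS_0)=\Bbbk(S')$ and with generic fiber $X''$. Resolve $\cX_0$ and run an MMP over $\cX_0$. Since $X''$ is terminal and $\Q$-factorial, the output again has generic fiber $X''$. Then run an MMP over $\cS_0$. Since $X''$ has Picard rank $1$, the birational steps do not change it. We obtain a Mori fiber space which is birational to $\cX$ and has generic fiber $X''$.

By rigidity, $X''$ is isomorphic to $X$ over an isomorphism of fields $\Bbbk(S')\cong\Bbbk$. Comparing dimensions shows that $S'$ is a point. Hence $X'=X''$ is locally factorial, with the same degree and index as $X$. By Theorem \ref{thm:tech} (3), the geometric generic fiber of $\cX\to\cS$ is K-polystable. So is the general fiber, because K-polystability is a constructible condition in families \cite{BLX22}.
\end{proof}

\section{A conjecture}

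We have not decided the K-stability of rigid Fano varieties which are not locally factorial and have $\alpha<\frac12$. For them Theorem \ref{thm:main} gives only a bound on $\delta$ and, under the index condition, slope stability. The obstacle is the inequality $(H^{c_i}\cdot Z_i)\ge1$ in Proposition \ref{prop:wronski}, together with the integrality of $\mu$ in Lemma \ref{lem:large}.

Odaka and Okada conjectured that all Fano manifolds of Picard rank $1$ are K-semistable, and Fujita \cite{Fu17} disproved this. His examples are rational. We propose the following substitute.

\begin{Conj}
A smooth $G$-solid $G$-Fano variety is K-polystable.
\end{Conj}

Proposition \ref{prop:small} uses no assumption on the other models, so it reduces the conjecture to admissible exceptional divisors with $\eta\ge A$. For these our argument needs the degrees and the singularities of the other models, which solidity alone does not seem to control.

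\end{document}
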